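\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pa}{pa}

\title{A Faster Cutting Plane Method and a Cubic Lower Bound\\ for Randomized Convex Feasibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the feasibility problem we may query a separation oracle for a convex set $K\subseteq[-R,R]^n$, and we must return a point of $K$ or certify that no ball of radius $\epsilon$ fits in $K$. Jiang, Lee, Song and Wong [STOC 2020] solved it with $O(n\log\kappa)$ oracle calls and $O(n^3\log\kappa)$ arithmetic operations, where $\kappa=nR/\epsilon$. They conjectured that this running time is optimal. We prove two results.
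\begin{itemize}
\item A deterministic cutting plane method makes $O(n\log\kappa)$ oracle calls and uses $O(n^2\log\kappa\cdot\min\{n,\log\kappa\})$ arithmetic operations. For $\kappa=n^{O(1)}$ this is $O(n^2\log^2 n)$ in place of $O(n^3\log n)$.
\item Once $\log\kappa$ exceeds a fixed polynomial in $n$, every randomized algorithm needs $\Omega(n^3\log\kappa)$ time, however many oracle calls it makes. The bound is unconditional and holds for algebraic computation trees. The set $K$ is fixed in advance, and the oracle may choose its separating hyperplanes adaptively.
\end{itemize}
\end{abstract}

\section{Introduction}

A cutting plane method searches for a point of a convex set $K$ by querying points and collecting the hyperplanes that separate them from $K$. The number of queries needed has long been understood \cite{ny83}. This paper concerns the computation between queries.

Vaidya \cite{v89} spends one matrix inversion per query. Lee, Sidford and Wong \cite{lsw15} reduced this to $n^2\log^{O(1)}\kappa$ operations, and the randomized method of Jiang, Lee, Song and Wong (JLSW) \cite{jlsw20} to $O(n^2)$. That is the price of a single matrix-vector product, and JLSW conjectured that the problem requires $\Omega(n^3\log\kappa)$ time \cite[Conjecture 1.7]{jlsw20}. \emph{Must every cut really cost $n^2$ operations?}

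The answer depends on the precision. Write $\ell=\log(2R/\epsilon)$, so that $\ell\le\log\kappa$.

\begin{theorem}[Main result: algorithm]\label{thm:upper}
There is a uniform deterministic algorithm for the feasibility problem that makes $O(n\ell)$ oracle calls and $O(n^2\ell\cdot\min\{n,\log\kappa\})$ arithmetic operations.
\end{theorem}

This improves the bound of JLSW whenever $\log\kappa=o(n)$. At high precision their bound cannot be improved. Define the \emph{cost} of a run as the number of arithmetic operations plus $n$ for each oracle call.

\begin{theorem}[Main result: lower bound]\label{thm:lower}
There is a constant $C$ such that the following holds for $n\ge C$ and $\log\kappa\ge n^C$. A randomized algorithm that solves the feasibility problem with probability at least $1/2$, for every set and every adaptive separation oracle, has worst-case cost $\Omega(n^3\log\kappa)$. This holds even if $K$ is promised to be a ball of radius $\epsilon$.
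\end{theorem}

In this range the randomized complexity of the problem is therefore $\Theta(n^3\log\kappa)$, as conjectured. Section~\ref{sec:model} specifies the model.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
{\bf Reference}&{\bf Year}&{\bf Oracle calls}&{\bf Arithmetic operations}\\ \hline\hline
\cite{v89}&1989&$n\log\kappa$&$n^{\omega+1}\log\kappa$\\ \hline
\cite{lsw15}&2015&$n\log\kappa$&$n^3\log^{O(1)}\kappa$\\ \hline
\cite{jlsw20}&2020&$n\log\kappa$&$n^3\log\kappa$\\ \hline
\cite{og26}&2026&$n\ell$&$n^3\ell$\\ \hline
Theorem~\ref{thm:upper}&2026&$n\ell$&$n^2\ell\min\{n,\log\kappa\}$\\ \hline
\end{tabular}
\caption{Uniform algorithms for the feasibility problem. Here $\omega$ is the matrix multiplication exponent.}
\end{table}

\subsection{Applications}

The standard reduction carries the algorithm over to convex minimization.

\begin{corollary}
Let $f$ be convex on $Q=[-R,R]^n$ and let $0<\alpha\le1$. A point $x\in Q$ with $f(x)-\min_Qf\le\alpha(\max_Qf-\min_Qf)$ can be found with $O(n\log(2/\alpha))$ first-order oracle calls and $O(n^2\log(2/\alpha)\log(n/\alpha))$ arithmetic operations.
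\end{corollary}
\begin{proof}
Let $x^*$ be a minimizer. The set $K=x^*+\alpha(Q-x^*)$ consists of acceptable points and contains a ball of radius $\alpha R$. Answer queries outside $Q$ with a facet of $Q$, and the others with a negated subgradient. If no query were acceptable, all these answers would be valid for $K$, and the algorithm would wrongly report that there is no ball. So the best query is acceptable.
\end{proof}

\subsection{Previous works}

The closest work is the recent preprint of Obozov and Gasnikov \cite{og26}. They give a deterministic method with $O(n^2)$ operations per iteration. They also propose the first lower bounds towards the conjecture, for oracles whose answer is a fixed function of the query.

For deterministic algorithms and $\ell\ge C\log n$, their lower bound is $\Omega(n^2\ell\min\{n,\ell\})$. For $\ell<n$ they match it with a precomputed decision tree, which can be exponentially large, and they leave open the complexity of uniform algorithms. Theorem~\ref{thm:upper} matches their lower bound with a uniform algorithm in the whole range.

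For randomized algorithms they obtain $\Omega(n^{7/3}\ell/\log^{4/3}n)$, and $\Omega(n^{5/2}\ell/\log n)$ if only $O(n\log\kappa)$ calls are allowed. Both bounds need $\ell$ to exceed an unquantified function of $n$. Theorem~\ref{thm:lower} reaches the conjectured bound, with no logarithmic loss and with a polynomial threshold, for adaptive oracles. Adaptive oracles are also the setting of the randomized memory lower bounds in \cite{yb26}. Our proofs use no result of \cite{og26}; shared ideas are credited in Section~\ref{sec:tech}.

\subsection{Discussion of optimality}

Theorem~\ref{thm:upper} counts arithmetic operations, as the other rows of the table do. It uses neither the floor function nor fast matrix multiplication. It does compute with numbers of $O(n\log\kappa)$ bits, and we claim no gain in bit complexity.

Two cases remain open for randomized algorithms. We do not determine their complexity when $\log\kappa<n^C$. Theorem~\ref{thm:lower} also does not cover algorithms that are correct only when the oracle is a fixed function of the query. For those algorithms it does not supersede the bounds of \cite{og26}.

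\subsection{Related works}

Unconditional lower bounds for exact dynamic and online matrix-vector multiplication appear in \cite{fhm01,cgl15}. A cutting plane method needs much less than an exact product, so we need a lower bound that tolerates approximation and random error. It builds on Ben-Or's method of counting connected components \cite{b83}.

\section{Our Techniques}\label{sec:tech}

\subsection{Rank-one updates and packed matrices}

In Vaidya's method a move of the center reweights every constraint. Our center solves a least squares problem whose matrix changes by rank one per iteration. Each iteration applies one of five local rules, and each rule raises a log-determinant potential by a constant. The method of \cite{og26} also uses local rules and one potential, but it recenters with a second matrix maintained by fast matrix multiplication.

With a single matrix, an iteration consists of $O(1)$ matrix-vector products and rank-one updates. We store each column as one long integer. This is the classical Kronecker substitution, or binary segmentation \cite{p84}. A product then takes $O(n)$ operations, followed by $O(n\log\kappa)$ comparisons to read off its digits. Rounding is controlled by a backward error argument of the kind used in \cite{gpv23}.

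\subsection{Hiding a direction behind a matrix}

The center of $K$ lies on the graph of a matrix $M$, and the oracle returns normals of the form $(v,Mv+\delta g)$. The useful part $g$ is buried under $Mv$. We show that a computation touching only a small multiple of $n^2$ stored numbers cannot find a vector well correlated with $g$.

The graph instance and a dimension count through critical points also underlie \cite{og26}, and our Lemmas~\ref{lem:isolate} and~\ref{lem:volume} are close to their deterministic argument. To handle randomness, we show that any computation path which lowers the variance of $g$ can be turned into a deterministic local test for $Mv$. The test intersects polynomially many translates of the path, all using the same stored numbers.

\subsection{An oracle that reveals little}

The oracle answers with $g-\mu$ in place of $g$, where $\mu$ is the shortest correction that cuts off the queries seen so far. This works until $\mu$ correlates with $g$, which takes $\Omega(n^2)$ time. The oracle has to check that its cuts are valid, and the checks leak information about $K$. We arrange them as in Kolmogorov's chaining, so that a whole phase leaks $O(1)$ nats. Gaussian observations, as in stochastic localization \cite{e13}, take us from one scale to the next.

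\medskip\noindent{\bf Organization.} Section~\ref{sec:pre} fixes the model and collects tools. Sections~\ref{sec:method} and~\ref{sec:ds} prove Theorem~\ref{thm:upper}. Sections~\ref{sec:matrix} and~\ref{sec:lower} prove Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations and model}\label{sec:model}

We assume $n\ge2$ and $\epsilon\le R$. Unmarked norms are Euclidean or spectral, $x_+=\max\{x,0\}$, and $\gamma$ is the standard Gaussian measure.

On a query $z$, a separation oracle reports that $z\in K$, or returns $c\ne0$ with $\ip{c}{x-z}\ge0$ for all $x\in K$. The oracle in our lower bound always separates strictly. The set $K$ is fixed before the run. An \emph{adaptive} oracle may choose $c$ using earlier queries and its own randomness. It does not see the memory or the coins of the algorithm.

An operation loads a constant, applies $+,-,\times,/$ or $\sqrt{\ }$ to earlier values, or branches on the sign of an earlier value. We assume that each division and square root is preceded by a sign test. The lower bound allows arbitrary trees of such operations and oracle calls, with arbitrary real constants. A randomized algorithm is a probability distribution over trees.

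\subsection{Basic tools}

\begin{fact}[\cite{m64}]\label{f:milnor}
A subset of $\R^D$ defined by polynomial equations of degree at most $6$ has at most $6\cdot11^{D-1}$ connected components.
\end{fact}

\begin{fact}[\cite{gj95,hw87}]\label{f:vc}
Suppose that membership in a family of sets, indexed by real parameters, is expressed by a formula over the reals with one quantifier block, $O(N)$ variables and $O(N)$ polynomial conditions of bounded degree. Then the family has VC dimension $N^{O(1)}$. Hence, for any probability measure and any $\eta\in(0,1)$, a sample of $(N/\eta)^{O(1)}$ independent points meets every member of measure at least $\eta$, with probability at least $1/2$.
\end{fact}

\begin{fact}[\cite{bl76}]\label{f:bl}
Let $x$ have density proportional to $\exp(-\|x-c\|^2/2\sigma^2)$ on a convex set, and let $z$ be its mean. Its covariance is at most $\sigma^2I$. The same holds for all exponential tilts, so $\E e^{\ip{h}{x-z}}\le e^{\sigma^2\|h\|^2/2}$ for every $h$.
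\end{fact}

\begin{fact}[Gaussians maximize entropy]\label{f:ent}
A random vector with covariance at most $\Sigma$ has differential entropy at most $\frac12\ln\det(2\pi e\Sigma)$.
\end{fact}

\section{Rank-One Cutting Plane Method}\label{sec:method}

\subsection{Main result}

Scale so that $R=1$. The method keeps a list of rows $(a_i,b_i,w_i,y_i)$. The slack $s_i(x)=\ip{a_i}{x}-b_i$ is nonnegative on $K$, the weight $w_i$ is a positive integer, and $y_i$ is a real multiplier. Put
\begin{gather*}
H=I+\sum_iw_ia_ia_i^\top,\qquad \tau_i=a_i^\top H^{-1}a_i,\qquad S=\sum_iw_i\|a_i\|,\\
z=H^{-1}\sum_iw_i(b_i+1)a_i,\qquad \hat y_i=1-s_i(z).
\end{gather*}
The leverage scores $w_i\tau_i$ are at most $1$ and sum to at most $n$.

Let $\theta>0$ be a small absolute constant, and then let $C_0$ be a large one. Start with no rows. In each iteration apply the first rule whose condition holds.
\begin{enumerate}
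\item {\bf Split.} If some $\tau_i\ge100\theta$, let $k=\lfloor y_i\sqrt{\tau_i/\theta}\rfloor$ and replace row $i$ by $(y_ia_i/k,\ y_ib_i/k,\ kw_i,\ 1)$.
\item {\bf Rescale.} If some $|y_i-1|\ge1/4$, make the same replacement with $k=1$.
\item {\bf Ascend.} If $\|\hat y-y\|_\infty\ge1/8$, move $y$ towards $\hat y$ by $\ell_\infty$-distance $1/8$.
\item {\bf Prune.} If some $\tau_i\le\theta^3$, set $y\gets\hat y$. If now $y_i\ge1+\theta^3$, rescale row $i$ as in Rule 2. Otherwise decrease $w_i$ by one, drop the row if $w_i=0$, and set $y$ to the new $\hat y$.
\item {\bf Cut.} Query $z$, and stop if $z\in K$. Otherwise scale the returned normal to a vector $a$ with $a^\top H^{-1}a=\theta$. Append it with $b=\ip az$ and weight $1$, and set $y$ to the new $\hat y$.
\end{enumerate}
Report that $K$ contains no $\epsilon$-ball as soon as $S>C_0\kappa^2$ or more than $C_0n\ell$ iterations have passed.

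\begin{theorem}[Rank-one method]\label{thm:method}
The method solves the feasibility problem in $O(n\ell)$ iterations. It keeps $O(n)$ rows, with $w_i=O(1)$ and with entries of magnitude $\kappa^{O(1)}$. This remains true if $z,\hat y_i,\tau_i$ and the normalization in Rule 5 are computed with additive error $\eta=\kappa^{-C_1}$, for a large enough constant $C_1$.
\end{theorem}

The analysis uses the functions
\begin{gather*}
D(y)=\min_x\Big(\|x\|^2-2\sum_iw_iy_is_i(x)\Big)-\sum_iw_i(y_i-1)^2,\qquad X=\sum_iw_i(\tau_i-\theta)_+,\\
\Phi=\ln\det H+\tfrac12D(y)-\theta^{-2/3}X-\theta^2\sum_iw_i .
\end{gather*}
Initially $\Phi=0$.

\begin{proof}[Proof of Theorem~\ref{thm:method}]
First suppose that all computations are exact. By Lemma~\ref{lem:progress}, each iteration raises $\Phi$ by a constant. If $K$ contains an $\epsilon$-ball, Lemma~\ref{lem:cap} bounds the number of iterations by $O(n\ell)$ and $S$ by $O(n\ell/\epsilon)=O(\kappa^2)$. So a report that there is no ball is correct.

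A row is appended only when all $\tau_i>\theta^3$, so there are at most $n\theta^{-3}+1$ rows. A split has $k\ge5$ and $kw_i\theta\le y_i^2w_i\tau_i/k\le1/2$, so all weights are at most $1/\theta$. We have $\|H\|\le1+S^2$. A query point $z=\sum_iw_i\hat y_ia_i$ has norm at most $2S$, so $|b_i|=O(\kappa^2)\|a_i\|$. This gives the size bounds.

Now allow errors. Every stored inequality remains exactly valid, because a new cut passes through the point actually queried. The size bounds follow as before, since the stopping rule bounds $S$. The estimates in Lemma~\ref{lem:progress} change in three ways. Conditions on $\tau_i$ and $\hat y_i$ hold up to $O(\eta)$. Using an estimate of $\hat y$ changes $D$ by at most $\kappa^{O(1)}\eta$. A new cut has slack at most $\kappa^{O(1)}\eta$ in absolute value at the true $z$. So each estimate changes by $\kappa^{O(1)}\eta$, with an exponent independent of $C_1$. For large $C_1$ the multipliers stay in $[0.6,1.4]$, and each iteration gains at least $\theta^6/4$.
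\end{proof}

\subsection{Progress of the potential}

\begin{lemma}[Progress]\label{lem:progress}
All multipliers stay in $[0.6,1.4]$, and each completed iteration raises $\Phi$ by at least $\theta^6/2$.
\end{lemma}
\begin{proof}
We begin with three observations.

First, $z$ minimizes $q(x)=\|x\|^2+\sum_iw_is_i(x)(s_i(x)-2)$, and $(z,\hat y)$ is the saddle point of the expression defining $D$. Thus $D$ is a concave quadratic with maximum $D(\hat y)=q(z)$, and $D(\hat y)-D(y)\ge\|\hat y-y\|^2$. Consider a row $a$ with $\tau=a^\top H^{-1}a$ and $r=1-s(z)$. Changing its weight by $\alpha=\pm1$ gives
\begin{equation}\label{eq:rank}
z'-z=\frac{\alpha r}{1+\alpha\tau}H^{-1}a,\qquad \max D'-\max D=\frac{\alpha r^2}{1+\alpha\tau}-\alpha .
\end{equation}

Second, suppose that the rows change so that $H'\succeq H$ or $H'\preceq H$. Then
\begin{equation}\label{eq:X}
X'\le\sum_jw_j'\big(a_j'^\top H^{-1}a_j'-\theta\big)_++\big(\tr[H^{-1}(H-H')]\big)_+ .
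\end{equation}
If $H'\succeq H$, passing from $H^{-1}$ to $H'^{-1}$ lowers every score. If $H'\preceq H$, it raises them by a weighted total of $\tr[(H'-I)(H'^{-1}-H^{-1})]\le\tr[H^{-1}(H-H')]$.

Third, the replacement in Rules 1 and 2 preserves the function $w_iy_is_i$, so it raises $D$ by $w_i(y_i-1)^2$. It multiplies $w_ia_ia_i^\top$ by $\lambda=y_i^2/k$. By concavity of the logarithm, $\ln\det H$ changes by $\ln(1+(\lambda-1)w_i\tau_i)\ge w_i\tau_i\ln\lambda$.

We now treat the rules in turn, assuming inductively that $y\in[0.6,1.4]$.

\emph{Split.} Here $5\le k\le1.4/\sqrt\theta$, $\lambda<1$ and $\tau_i\le\sqrt{\tau_i}\le2k\sqrt\theta$. By \eqref{eq:X},
\[
X'-X\le kw_i(y_i^2\tau_i/k^2-\theta)-w_i(\tau_i-\theta)+(1-\lambda)w_i\tau_i=-(k-1)w_i\theta .
\]
The gain is at least $(k-1)w_i(\theta^{1/3}-\theta^2)-O(kw_i\sqrt\theta\ln(1/\theta))\ge\theta^{1/3}$.

\emph{Rescale.} Here $\tau_i<100\theta$ and $\lambda\in[1/3,2]$. So $\ln\det H$ falls, and $X$ rises, by at most $O(w_i\theta)$. The gain is at least $w_i(1/32-O(\theta^{1/3}))$.

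\emph{Ascend.} By concavity, $D$ rises by at least $(D(\hat y)-D(y))/(8\|\hat y-y\|_\infty)\ge1/64$.

\emph{Prune.} Setting $y\gets\hat y$ does not lower $D$. If the row is rescaled, then $H$ grows and the row's score stays below $\theta$. So $X$ does not rise, while $D$ rises by at least $\theta^6$. Otherwise $0<\hat y_i<1+\theta^3$. By \eqref{eq:rank} and \eqref{eq:X}, $\ln\det H$ and $D$ fall by $O(\theta^3)$ at most, and $X$ rises by at most $\theta^3$. The gain is at least $\theta^2-O(\theta^{7/3})$.

\emph{Cut.} Here $r=1$ and $\tau=\theta$, and $X$ does not rise. The gain is at least $\ln(1+\theta)-\theta/2-\theta^2\ge\theta/4$.

It remains to check the multipliers. Rules 1 and 2 only reset one of them to $1$. After Rule 3 all of them are within $3/8$ of $1$. When Rule 4 or 5 applies, the same holds for $\hat y$, and all $\tau_j<100\theta$. By \eqref{eq:rank} and Cauchy--Schwarz, each $\hat y_j$ then moves by $O(\theta)$. A new row receives the multiplier $1/(1+\theta)$.
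\end{proof}

\begin{lemma}[Upper bound]\label{lem:cap}
If $K$ contains a ball of radius $\epsilon$, then $\Phi\le O(n\ell)-\epsilon S/4$.
\end{lemma}
\begin{proof}
The center $x^*$ of the ball has $s_i(x^*)\ge\epsilon\|a_i\|$ and $\|x^*\|^2\le n$. Hence $D(y)\le n-\epsilon S$. The singular values of the matrix with rows $\sqrt{w_i}a_i^\top$ sum to at most $S$. Using $1+x^2\le(1+x)^2$ and Jensen's inequality, $\ln\det H\le2n\ln(1+S/n)$. With $u=\epsilon S/n$ we obtain
\[
\Phi\le2n\ln(1/\epsilon)+2n\ln(1+u)+n(1-u)/2\le O(n\ell)-nu/4. \qedhere
\]
\end{proof}

\section{Packed Data Structure for Inverse Maintenance}\label{sec:ds}

\subsection{Main result}

\begin{theorem}[Cost per iteration]\label{thm:ds}
Each iteration of the method can be carried out, to the accuracy required by Theorem~\ref{thm:method}, in $O(n\min\{n,\log\kappa\})$ operations.
\end{theorem}

Theorems~\ref{thm:method} and~\ref{thm:ds} together give Theorem~\ref{thm:upper}.

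\begin{proof}
An iteration changes at most one triple $(a_i,b_i,w_i)$. It changes $H$ to $H'=H+\alpha aa^\top$ with $|\alpha|=O(1)$. We maintain the rows, $S$ and $\sum_iw_i(b_i+1)a_i$ exactly, in $O(n)$ operations. The integer $k$ in Rule 1 is bounded, so it is found by comparisons. If $\log\kappa\ge n$, we maintain $H^{-1}$ and all $\tau_i$ by the Sherman--Morrison formula, in $O(n^2)$ operations.

Otherwise let $p=\lceil C_2\log\kappa\rceil$ for a large constant $C_2$. Bisection rounds a number of magnitude $\kappa^{O(1)}$ to a multiple of $2^{-p}$ in $O(p)$ operations. We store two matrices using Lemma~\ref{lem:pack}, after scaling them to integers. One is the matrix $\tilde A$ of rounded rows $\tilde a_i$. The other is a symmetric matrix $G\approx H^{-1}$, initially $I$, whose entries are multiples of $2^{-3p}$. We also store the numbers $\tilde\tau_j=\tilde a_j^\top G\tilde a_j$.

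To process an update, round $a$ to $\tilde a$, round $G\tilde a$ to $u$, and round $\alpha/(1+\alpha a^\top u)$ to $\beta$. Then set
\[
G\gets G-\beta uu^\top,\qquad \tilde\tau_j\gets\tilde\tau_j-\beta(\tilde Au)_j^2 .
\]
Replacing a row of $\tilde A$ is a rank-one update, and we recompute $\tilde\tau_i$ for that row. The estimates of $z$ and $\hat y$ take one product with each matrix. In Rule 5 we first scale the normal $c$ so that $\|c\|_\infty=1$. Then $c^\top H^{-1}c\ge\kappa^{-O(1)}$, and one more product estimates it. An iteration thus takes $O(np)$ operations.

It remains to bound $e=\|G^{-1}-H\|$. Suppose $e\le1/2$. Since $H,H'\succeq I$, both $G^{-1}$ and $G^{-1}+\alpha aa^\top$ have all eigenvalues in $[1/2,\kappa^{O(1)}]$. The number $1+\alpha a^\top Ga$ is an eigenvalue of $G(G^{-1}+\alpha aa^\top)$, so it is at least $\kappa^{-O(1)}$. By the Sherman--Morrison formula, the new $G$ is within $\kappa^{O(1)}2^{-p}$ of $(G^{-1}+\alpha aa^\top)^{-1}$. Hence $e$ grows by an additive $\kappa^{O(1)}2^{-p}$, with an exponent independent of $C_2$. There are $\kappa^{O(1)}$ iterations, and $\|G-H^{-1}\|\le2e$. So for large $C_2$ all estimates have error at most $\eta$.
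\end{proof}

\subsection{Packed matrices}

\begin{lemma}[Packed matrix]\label{lem:pack}
Consider integer matrices and vectors of dimensions $O(n)$, where the dimensions and the magnitudes of all entries are at most $2^b$. A matrix $B$, initially $0$ or $I$, can be stored so that $B\gets B+uv^\top$ takes $O(n)$ operations. Initialization and the computation of $Bx$ take $O(nb)$ operations.
\end{lemma}
\begin{proof}
Let $L=2^{3b+2}$, and store the numbers $c_j=\sum_iB_{ij}L^i$. An update computes $\sum_iu_iL^i$ once and adds $v_j$ times this number to each $c_j$. For a product, compute
\[
\sum_jx_jc_j+2^{3b}\sum_iL^i=\sum_i\big((Bx)_i+2^{3b}\big)L^i .
\]
The coefficients on the right lie in $[0,L)$, so they are the base-$L$ digits of this integer. Its $O(nb)$ bits are read from the top, by comparing with and subtracting powers of two.
\end{proof}

\section{A Hard Matrix}\label{sec:matrix}

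\subsection{Main result}

\begin{definition}[$(N,t)$-set]
A \emph{system of size $N$} consists of at most $N$ conditions of the forms $x=x'+x''$, $x=x'x''$, $x\ge0$ and $x>0$, in at most $N$ variables. The variables are divided into inputs, at most $t$ parameters, and auxiliary variables. Fix real values of the parameters. The inputs for which some values of the auxiliary variables satisfy the system form an \emph{$(N,t)$-set}.
\end{definition}

The parameters stand for the stored numbers that a computation reads. They may depend on $M$ in any way. For $M\in[0,1]^{d\times d}$ and $\delta\in(0,1)$, write
\[
a(v,g)=(v,\ Mv+\delta g)\in\R^{2d}.
\]
In probability statements, $v$ is uniform in $[-1,1]^d$, and $g\sim N(0,I_d)$ is independent of $v$.

\begin{theorem}[Hard matrix]\label{thm:matrix}
Fix $\beta\in(0,1/4)$. Let $d$ be large, $N=d^4$, $t=\lfloor\beta d^2/4\rfloor$, and $\log(1/\delta)\ge d^{C_3}$ for a large constant $C_3$. There is a matrix $M\in[0,1]^{d\times d}$ with the following property.

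Let $A_1,A_2,\dots$ be at most $2^{N/2}$ disjoint $(N,t)$-sets. Suppose that there are vectors $u_j$ such that
\[
\|g-u_j\|^2\le\|g\|^2-3\beta d\qquad\text{whenever }a(v,g)\in A_j .
\]
Then $\Pr[a(v,g)\in\bigcup_jA_j]=O(1/\sqrt d)$.
\end{theorem}

Call $v$ \emph{bad} for a set $A$ if $F=\{g:a(v,g)\in A\}$ has $\gamma(F)\ge2^{-N}$ and the covariance of $g$ conditioned on $F$ has trace at most $(1-2\beta)d$.

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Take $M$ from Lemma~\ref{lem:variance} below. With probability at least $1-2^{-N/2}$, the vector $v$ is bad for no $A_j$. Fix such a $v$, and let $F_j=\{g:a(v,g)\in A_j\}$. The sets with $\gamma(F_j)<2^{-N}$ have total measure at most $2^{-N/2}$. Each of the others satisfies
\[
\E\big[\|g\|^2\mid F_j\big]\ge3\beta d+\E\big[\|g-u_j\|^2\mid F_j\big]\ge(1+\beta)d .
\]
They are disjoint, so their total measure is at most $\E\big|\|g\|^2-d\big|/(\beta d)\le\sqrt{2d}/(\beta d)$.
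\end{proof}

\subsection{From small variance to isolation}

Let $A$ be a set of triples $(v,\omega,w)$ with $v,w\in\R^d$, and let $E\subseteq\R^d$ be a subspace. We say that $A$ \emph{$\delta$-isolates} at $(v,\omega,E)$ if
\[
(v,\omega,Mv)\in A\quad\text{and}\quad(v,\omega,Mv+h)\notin A\ \text{ for all }h\in E\text{ with }\|h\|=\delta .
\]
The next lemma is proved in Section~\ref{sec:rare}.

\begin{lemma}[Isolation is rare]\label{lem:isolate}
Let $d^2\le N\le2^d$, $2\le k\le d$, $t+1\le dk/2$ and $0<\delta<1$. Let $v,\omega,E$ be independent, where $v$ is uniform in $[-1,1]^d$, $\omega$ has any fixed distribution, and $E$ is a uniformly random $k$-dimensional subspace. There is $M\in[0,1]^{d\times d}$ such that every $(N,t)$-set $\delta$-isolates with probability at most $2^{O(N)}\delta^{k/4}$.
\end{lemma}

\begin{lemma}[Variance]\label{lem:variance}
With the parameters of Theorem~\ref{thm:matrix}, there is $M$ such that $\Pr[v\text{ is bad for }A]\le2^{-N}$ for every $(N,t)$-set $A$.
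\end{lemma}
\begin{proof}
Put $k=\lceil\beta d\rceil-1$ and $\rho=N^{-2}$. For now let $M$ be arbitrary. Let $v$ be bad for $A$, let $F$ be the corresponding set, and write $\E_F$ for expectation over $g$ conditioned on $F$.

\emph{Small shifts lose measure.} At least $\beta d$ eigenvalues of the conditional covariance are at most $1-\beta$, since otherwise its trace would exceed $(1-\beta)^2d$. So there is a $k$-dimensional subspace $E_0$, orthogonal to $\E_Fg$, in which every unit direction has variance at most $1-\beta$. The orthogonal group is covered by $N^{O(d^2)}$ balls of radius $N^{-3}$. Hence, with probability at least $N^{-O(d^2)}$, every unit vector of $E$ is within $N^{-3}$ of a unit vector of $E_0$. Assume this event.

For any unit vector $e$, the variable $Z=\ip eg$ satisfies $\E_Fe^{Z^2/4}\le2^N\sqrt2$. Jensen's inequality gives $\E_Fe^{Z^2/(4N)}\le3$. Thus $\E_FZ^2=O(N)$ and $\E_F|Z|^3e^{\rho|Z|}=O(N^{3/2})$. For $e\in E$, comparison with the nearby vector of $E_0$ gives
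\[
|\E_FZ|=O(N^{-5/2}),\qquad \E_FZ^2\le1-\beta+O(N^{-5/2}).
\]
For $h=\rho e$, a Taylor expansion now yields
\[
\frac{\gamma(F-h)}{\gamma(F)}=e^{-\rho^2/2}\E_Fe^{\rho Z}\le\exp\Big(-\frac{\beta\rho^2}2+O(\rho^2N^{-1/2})\Big)\le1-\frac{\beta\rho^2}4 .
\]
So the set $\{g:g+h\notin F\}$ has probability at least $\beta\rho^2/4$ conditioned on $F$.

\emph{A sample detects all shifts.} By Fact~\ref{f:vc} there is $s=N^{O(1)}$, independent of $M,A,v$ and $\delta$, with the following property. With probability at least $1/2$, a sample of $s$ points conditioned on $F$ meets all these sets, for $h\in E$ with $\|h\|=\rho$.

Let $g_1,\dots,g_s$ be independent standard Gaussians, let $\omega=(\delta g_1,\dots,\delta g_s)$, and define
\[
A'=\{(v,\omega,w):(v,w+\omega_i)\in A\text{ for all }i\le s\}.
\]
This is an $(O(sN),t)$-set, because the copies of $A$ share their parameters. All $g_i$ lie in $F$ with probability at least $2^{-Ns}$. So, for each bad $v$, the set $A'$ $\rho\delta$-isolates with probability at least $2^{-Ns-1}N^{-O(d^2)}$.

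Choose $M$ by Lemma~\ref{lem:isolate}, for size $O(sN)$, radius $\rho\delta$ and this distribution of $\omega$. Then $\Pr[v\text{ is bad for }A]\le2^{O(sN)}\delta^{k/4}$, which is at most $2^{-N}$ for large $C_3$.
\end{proof}

\subsection{Upper bounding the probability of isolation}\label{sec:rare}

We need a version of Ben-Or's bound with free parameters.

\begin{lemma}[Volume of isolated points]\label{lem:volume}
Let $f(\zeta,W,u)\ge0$ be a polynomial of degree at most $6$ in $D$ variables, with $\zeta\in\R^t$ and $W\in\R^m$. Put $Z_\zeta=\{W:f(\zeta,W,u)=0\text{ for some }u\}$. Call $W$ \emph{isolated} if there are $\zeta$ and an open set $U$ such that
\[
W\in U\subseteq W+[-\delta,\delta]^m,\qquad W\in Z_\zeta,\qquad Z_\zeta\cap\partial U=\emptyset .
\]
For $B\ge\delta$, the isolated points in $[-B,B]^m$ have outer measure at most $2^{O(D)}(B/\delta)^{t+1}\delta^m$.
\end{lemma}
\begin{proof}
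Write $X=(W,u)$. By Sard's theorem, the map $(\zeta,\lambda,X)\mapsto X+\lambda\nabla_Xf(\zeta,X)$ has a regular value $o$. Its preimage $Y$ is a manifold of dimension $t+1$, defined by equations of degree at most $6$. Let $\Gamma$ be the projection of $Y$ to the coordinates $W$.

Let $W_0$ be isolated, with witnesses $\zeta$ and $U$, and let $X_0=(W_0,u_0)$ satisfy $f(\zeta,X_0)=0$. Minimize $2\lambda f(\zeta,X)+\|X-o\|^2$ subject to $W\in\overline U$. A minimizer has $\|X-o\|\le\|X_0-o\|$ and $2\lambda f\le\|X_0-o\|^2$. On the compact set where $W\in\partial U$ and $\|X-o\|\le\|X_0-o\|$, the function $f$ is bounded away from zero. So for large $\lambda$ the minimizer has $W\in U$, and the gradient vanishes there. Thus $\Gamma$ meets $U$. Every isolated point is therefore within $\ell_\infty$-distance $\delta$ of $\Gamma$.

Take a grid of side $\delta$. The projection of $\Gamma$ to more than $t+1$ coordinates is a null set. So, after a generic shift of the grid, $\Gamma$ misses all grid flats of codimension greater than $t+1$.

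For each closed cell meeting $\Gamma\cap[-2B,2B]^m$, choose a face of least dimension that meets $\Gamma$. The relative boundary of this face misses $\Gamma$. So the face contains a whole component of the intersection of $\Gamma$ with the flat that it spans. There are at most $2^m(7B/\delta)^{t+1}$ relevant flats. Each intersection has $2^{O(D)}$ components, by Fact~\ref{f:milnor} applied to the corresponding section of $Y$. Each component lies in at most $2^m$ cells. Hence there are at most $2^{O(D)}(B/\delta)^{t+1}$ such cells, and the $\delta$-neighborhood of each has volume $(3\delta)^m$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:isolate}]
Fix a system. Draw $d$ independent triples $(v_j,\omega_j,E_j)$, and let $V$ be the matrix with columns $v_j$. Let $I(M)$ be the indicator that one choice of the parameters $\delta$-isolates at all $d$ triples.

Fix the triples. The indicator depends on $M$ only through the vectors $w_j=Mv_j$, which have norm at most $d^2$. The map $M\mapsto MV$ has Jacobian $|\det V|^d$. Fix the component of each $w_j$ orthogonal to $E_j$. Collect the other components, in orthonormal coordinates, into $W\in\R^{dk}$.

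Take $d$ copies of the system with shared parameters. Replace $x\ge0$ by $x=u^2$, and $x>0$ by $xu^2=1$, with new variables $u$. Summing the squares of all equations gives a polynomial $f$ as in Lemma~\ref{lem:volume}, with $D=O(dN)$. If $I(M)=1$, then $W$ is isolated, with $U$ a product of $d$ open balls of radius $\delta$. Integrating over the orthogonal components gives
\[
|\det V|^d\int_{[0,1]^{d\times d}}I(M)\,dM\le(2d^2)^{d^2}\,2^{O(dN)}(d^2/\delta)^{t+1}\delta^{dk}\le2^{O(dN)}\delta^{dk/2}.
\]
There are $N^{O(N)}\le2^{O(dN)}$ systems. Average over the triples and sum over the systems. This shows that a single $M$ satisfies, for every system,
\begin{equation}\label{eq:moment}
\E\big[|\det V|^dI(M)\big]\le2^{O(dN)}\delta^{dk/2}.
\end{equation}

Suppose that some $(N,t)$-set isolates with probability $p>0$. Let $\E'$ denote expectation conditioned on its isolating at every triple. The $v_j$ remain independent and identically distributed, with density at most $1/p$. By Fact~\ref{f:ent}, $\det\E'v_1v_1^\top\ge p^2(2\pi e)^{-d}$. Expanding the determinant gives $\E'(\det V)^2=d!\det\E'v_1v_1^\top$. By Jensen's inequality, the left side of \eqref{eq:moment} is at least
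\[
p^d\big(\E'(\det V)^2\big)^{d/2}\ge p^{2d}(2\pi e)^{-d^2/2}.
\]
Taking $2d$-th roots proves the lemma.
\end{proof}

\section{Lower Bound for Randomized Algorithms}\label{sec:lower}

Suppose that an algorithm has cost at most $T$ and succeeds with probability at least $1/2$. Truncate all its trees at cost $T$. Repeat it with fresh coins, querying each output, until the oracle confirms a point of $K$. If a repetition outputs no point, query the origin. For every $\epsilon$-ball and every adaptive oracle, the expected cost is $O(T+n)$. We construct a random ball and an oracle for which the expected cost of this repeated algorithm is $\Omega(n^3\log\kappa)$.

\subsection{The instance and the oracle}

Let $d=\lfloor n/2\rfloor$. For odd $n$, pad all centers and normals with a zero. Scale so that $R=n$, and put $\delta=\epsilon^{1/3}$. Then $\log(1/\delta)=\Theta(\log\kappa)$. Let $\beta$ be a small absolute constant, fixed in Lemma~\ref{lem:info}, and take $M$ from Theorem~\ref{thm:matrix}.

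Put $\Lambda(x)=(-M^\top x,x)$. Draw $x^*$ from $N(0,I_d)$ conditioned on $[-1,1]^d$, and let $K$ be the closed $\epsilon$-ball around $\Lambda(x^*)$. For a point $p=(y,x)\in\R^d\times\R^d$, write $r(p)=y+M^\top x$. For every $z\in\R^d$,
\begin{equation}\label{eq:ip}
\ip{a(v,g)}{p-\Lambda(z)}=\ip v{r(p)}+\delta\ip g{x-z}.
\end{equation}
Also $\|a(v,g)\|\le d^2$ whenever $v\in[-1,1]^d$ and $\|g\|\le d$.

\paragraph{Rounds.} The oracle keeps a scale $\sigma$, initially $1$. During the rounds it consults $x^*$ in only two ways. A \emph{test} asks whether $x^*$ lies in a halfspace determined by the past. A \emph{hint} is a sample of $N(x^*,\sigma^2I)$, after which $\sigma^2$ is halved.

The \emph{history} consists of the algorithm's coins, the hints, the outcomes of tests, and the oracle's other random choices. Given the history, $x^*$ has density proportional to $\exp(-\|x-c\|^2/2\sigma^2)$ on a convex set, for some $c$. This density is determined by the tests and hints alone, so the oracle knows it.

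Let $z$ and $\Sigma$ be the conditional mean and covariance at the start of a round. If $\tr\Sigma\le\sigma^2d/4$, the round consists of one hint. Otherwise it is a \emph{phase}. Put $J=\lfloor2\log_2(1/\delta)\rfloor$. After $J$ hints or $dJ$ rounds, whichever comes first, the oracle switches to any valid strategy. Thus $\sigma\ge\delta$ throughout.

\paragraph{A phase.} A phase begins with a query waiting for an answer. Draw $g\sim N(0,I_d)$, and draw $v,\xi_1,\dots,\xi_d$ uniformly from $[-1,1]^d$, all independently. The phase ends at once unless $\|g\|\le d$ and the \emph{entry test}
\[
\ip g{x^*-z}\ge\sigma\sqrt d/4
\]
passes. Then the $i$-th query $p$ of the phase is handled as follows.
\begin{enumerate}
\item If $|\ip{a(\xi_i,0)}p|>d^2\epsilon$, answer with whichever of $\pm a(\xi_i,0)$ has negative inner product with $p$, and go on to the next query.
\item If $\|r(p)\|_\infty>d^4\epsilon$, end the phase.
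\item Let $\mu$ be the shortest vector such that $\ip{a(v,g-\mu)}{p'-\Lambda(z)}\le d^5\epsilon$ for all queries $p'$ of this phase that reached this step, including $p$. If $\|\mu\|^2\ge4\beta d$, end the phase.
\item If $\mu$ has changed, run the chain test defined below. If it fails, end the phase.
\item Answer with $a(v,g-\mu)$.
\end{enumerate}
The phase also ends after $d$ answers. An unanswered query passes to the next round.

By \eqref{eq:ip} and Step 2, the vector $g$ is feasible in Step 3. The feasible sets are convex and nested. Let $0=\mu_0,\mu_1,\dots$ be the distinct successive values of $\mu$. The projection inequality gives
\begin{equation}\label{eq:proj}
\|g-\mu_j\|^2\le\|g\|^2-\|\mu_j\|^2,\qquad\|\mu_j-\mu_i\|^2\le\|\mu_j\|^2-\|\mu_i\|^2\quad(i<j).
\end{equation}

\paragraph{Chain tests.} Put $\nu_j=\|\mu_j\|^2/(4\beta d)$. These numbers increase strictly, and they lie in $[0,1)$ as long as Step 4 is reached. The \emph{level} of $j\ge1$ is the least $k\ge1$ with $\lfloor2^k\nu_j\rfloor>\lfloor2^k\nu_{j-1}\rfloor$. Its \emph{parent} $\pa(j)$ is the least $i$ with $\lfloor2^{k-1}\nu_i\rfloor=\lfloor2^{k-1}\nu_j\rfloor$. The chain test for $j$ is
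\[
\ip{\mu_j-\mu_{\pa(j)}}{x^*-z}\le2^{-k/4}\sigma\sqrt d/50 .
\]
We have $\pa(j)<j$, and the parent is $0$ or has smaller level. At most $2^k$ indices have level $k$. By \eqref{eq:proj},
\begin{equation}\label{eq:link}
\|\mu_j-\mu_{\pa(j)}\|^2\le8\beta d\,2^{-k}.
\end{equation}

\begin{lemma}[Validity]\label{lem:valid}
Every answer given in a phase strictly separates the query from $K$.
\end{lemma}
\begin{proof}
By \eqref{eq:ip}, $|\ip{a(\xi_i,0)}{\cdot}|\le d^2\epsilon$ on $K$. This covers Step 1. In Step 5, sum the chain tests along the ancestors of the current index:
\[
\ip\mu{x^*-z}\le\frac{\sigma\sqrt d}{50}\sum_{k\ge1}2^{-k/4}\le\frac{\sigma\sqrt d}8 .
\]
By \eqref{eq:proj}, $\|g-\mu\|\le d$. The entry test and \eqref{eq:ip} then give, for $p'\in K$,
\[
\ip{a(v,g-\mu)}{p'-\Lambda(z)}\ge\delta\sigma\sqrt d/8-d^2\epsilon>d^5\epsilon ,
\]
where we used $\sigma\ge\delta$ and $\epsilon=\delta^3$. At the query, this quantity is at most $d^5\epsilon$.
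\end{proof}

\subsection{Information and cost of a phase}

In this subsection we condition on the history at the start of a phase. The \emph{nominal run} is the run of the phase in which all tests are treated as passed. It is a function of $v,g,\xi_1,\dots,\xi_d$, so it is independent of $x^*$. The actual run follows it until a test fails.

\begin{lemma}[Information]\label{lem:info}
There are absolute constants $c_1,\beta>0$ such that a phase reveals at most $2$ nats of information about $x^*$. Moreover, with probability at least $3c_1/4$, we have $\|g\|\le d$ and no test fails.
\end{lemma}
\begin{proof}
We have $\E\|x^*-z\|^2>\sigma^2d/4$, and Fact~\ref{f:bl} gives $\E\|x^*-z\|^4=O(\sigma^4d^2)$. By the Paley--Zygmund inequality, $\|x^*-z\|\ge\sigma\sqrt d/4$ with constant probability. Given such an $x^*$, the entry test passes with probability at least $0.15$. Also $\Pr[\|g\|>d]\le1/d$. So both entry conditions hold with probability at least some $c_1>0$ that does not depend on $\beta$.

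Fix the nominal run. By \eqref{eq:link} and Fact~\ref{f:bl}, a chain test of level $k$ fails with probability at most
\[
p_k=\exp\big(-2^{k/2}/(40000\beta)\big).
\]
Choose $\beta<1/4$ so small that $\sum_{k\ge1}2^k\sqrt{p_k}\le c_1/4$. A union bound gives the second claim.

Given the nominal run, the phase reveals only which test fails first, if any. We bound the entropy of this outcome. The outcomes ``entry test'' and ``none'' contribute at most $1/e$ each. Since $-p\ln p\le\sqrt p$, the chain tests contribute at most $c_1/4$.
\end{proof}

\begin{lemma}[Cost]\label{lem:cost}
There is a constant $c_2>0$ such that, with probability at least $c_1/2$, the algorithm incurs cost at least $T_0=c_2d^2$ during the phase.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:info}, it suffices to show that the nominal run has $\|g\|\le d$ and ends before cost $T_0$ with probability $o(1)$.

Giving $d$ answers requires $d-1$ new oracle calls, which cost more than $T_0$. The $i$-th query $p$ is independent of $\xi_i$, and $\ip{a(\xi_i,0)}p=\ip{\xi_i}{r(p)}$. So a query with $\|r(p)\|_\infty>d^4\epsilon$ gets past Step 1 with probability at most $d^{-2}$. Hence Step 2 ends the nominal run with probability at most $1/d$.

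It remains to treat the runs that end in Step 3 before cost $T_0$. Fix $\xi_1,\dots,\xi_d$. Since $a(v,g-\mu)=a(v,g)-(0,\delta\mu)$, such a run can be computed from the input $a(v,g)$. Let $u$ be the last $\mu$, with each coordinate rounded down to a multiple of $d^{-2}$. By \eqref{eq:proj}, both $\|\mu\|$ and $\|g-\mu\|$ are at most $d$, and
\begin{equation}\label{eq:gain}
\|g-u\|^2\le\|g-\mu\|^2+1\le\|g\|^2-3\beta d .
\end{equation}
Group the runs by the outcomes of the algorithm's branches, the outcomes of Step 1, the number of queries, and $u$. There are $3^{T_0+d}d^{O(d)}\le2^{N/2}$ groups, where $N=d^4$. For each group we write a system, with input $a(v,g)$, that states the following.
\begin{itemize}
\item The algorithm performs its operations and takes the given branches. Its constants, and the values from before the phase that it uses, are parameters.
\item Step 1 has the given outcomes. The vectors $a(\xi_i,0)$ that are used are parameters.
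\item Each $\mu$ satisfies the Karush--Kuhn--Tucker conditions of the quadratic program in Step 3. The last $\mu$, and no earlier one, has $\|\mu\|^2\ge4\beta d$, and it rounds to $u$. The parameters here are $\Lambda(z)$, $u$ and $O(1)$ scalars.
\item The outer inequality in \eqref{eq:gain} holds. It is affine in $g$, and hence in $a(v,g)$, so it needs $2d+1$ parameters.
\end{itemize}
There are at most $T_0/n+1$ queries. So the system has size $O(d^3)\le N$, and it has $O(T_0+d)$ parameters. For small $c_2$ this is at most $\beta d^2/4$ parameters.

The Karush--Kuhn--Tucker conditions determine each $\mu$ uniquely. Hence the input determines the whole computation, and different groups give disjoint sets. By Theorem~\ref{thm:matrix}, their union has probability $O(1/\sqrt d)$.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $h$ be the total number of hints, and let $P$ be the total number of phases. By Fact~\ref{f:ent}, a hint reveals at most $\frac12\ln\det(I+\Sigma/\sigma^2)\le d/8$ nats. By the chain rule and Lemma~\ref{lem:info}, the mutual information between $x^*$ and the final history is at most $\frac d8\E h+2\E P$.

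The initial density of $x^*$ is at most $1$, so its entropy is nonnegative. The final conditional covariance is at most $2^{-h}I$. So the same mutual information is at least $\frac d2(\ln2\cdot\E h-\ln(2\pi e))$. Combining the two bounds,
\[
2\E P\ge0.2\,d\E h-1.5\,d .
\]
If $\Pr[h=J]\ge1/2$, this gives $\E P=\Omega(dJ)$. Otherwise, with probability at least $1/2$ all $dJ$ rounds take place and $P\ge(d-1)J$. Again $\E P=\Omega(dJ)$.

By Lemma~\ref{lem:valid}, the oracle is valid and confirms no point during the rounds. So the repeated algorithm runs through all the phases. By Lemma~\ref{lem:cost}, its expected cost is at least
\[
\frac{c_1}2\,T_0\,\E P=\Omega(d^3J)=\Omega(n^3\log\kappa).
\]
This expectation is $O(T+n)$, so $T=\Omega(n^3\log\kappa)$.
\end{proof}

\end{document}
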